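\documentclass[11pt,a4paper]{amsart}
\title[Orbifold Blow-Ups and Motivic Zeta Functions]{Gromov--Witten Invariants of Orbifold Blow-Ups and the Irrationality of Motivic Zeta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
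\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\KVar}{K_0(\mathrm{Var}_{\CC})}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\newcommand{\lp}{(\!(}
\newcommand{\rp}{)\!)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety whose maximal rationally connected quotient has dimension at least two. We prove that the symmetric powers of $X$ lie in no finitely generated subring of the Grothendieck ring of varieties, even after the class of the affine line is inverted. Thus the Denef--Loeser rationality conjecture for Kapranov's zeta function fails for every such $X$, and in particular for every non-uniruled $X$ of dimension at least two. The proof uses genus-zero Gromov--Witten theory. We attach two integers to each formal summand of the quantum connection of an orbifold, determine how these change under blow-ups and root constructions, and bound them for products.
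\end{abstract}

\maketitle

\section{Introduction}

The Grothendieck ring $\KVar$ is generated by smooth projective varieties, and all additive relations between them come from blow-ups~\cite{Bittner}. Any part of Gromov--Witten theory that behaves additively under blow-up is therefore an invariant of classes in this ring. Coates--Lutz--Shafi determined the genus-zero invariants of a blow-up whose centre is a complete intersection of convex line bundles~\cite{CLS}, and Iritani then decomposed the quantum connection of the blow-up along any smooth centre~\cite{IritaniBlowups}. In this paper we extend a numerical form of this decomposition to orbifolds, and use it to answer a question about symmetric powers.

Write $\LL$ for the class of the affine line. Kapranov's \emph{motivic zeta function} of a variety $X$ is
\[
Z_X(t) = \sum_{N \geq 0} [\Sym^N X] \, t^N.
\]
We call a power series over a ring \emph{rational} if it is a quotient $f/g$ of polynomials with $g(0) = 1$. Kapranov showed that $Z_X$ is rational when $X$ is a curve~\cite{Kapranov}. Larsen and Lunts showed that this fails for surfaces~\cite{LL2003,LL2004}, using invariants that vanish on $\LL$. Denef and Loeser conjectured that $Z_X$ always becomes rational once $\LL$ is inverted~\cite[Conjecture~7.5.1]{DenefLoeser}.

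Recall that a smooth projective variety $X$ has a maximal rationally connected (MRC) fibration $X \dashrightarrow B$, and that $\dim B = \dim X$ exactly when $X$ is not uniruled.

\begin{theorem}[see \S\ref{proof of main}] \label{main}
Let $X$ be a smooth complex projective variety whose MRC quotient has dimension at least two. Then the classes $[\Sym^N X]$, $N \geq 0$, are not contained in any finitely generated $\QQ$-subalgebra of $\big(\KVar/(\LL - 1)\big) \otimes \QQ$.
\end{theorem}

\noindent The coefficients of a rational power series lie in a finitely generated subring, and $\KVar[\LL^{-1}]$ maps to the ring in Theorem~\ref{main}. Hence:

\begin{corollary} \label{main corollary}
Let $X$ be a smooth complex projective variety. If $Z_X$ is rational over $\KVar[\LL^{-1}]$, then $X$ is either rationally connected or a rationally connected fibration over a curve.
\end{corollary}

\noindent No stronger restriction on the MRC quotient is possible, as $C \times \PP^k$ has rational zeta function for every curve $C$. Note that there is no hypothesis on the dimension or on the Hodge numbers of $X$.

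The proof has two steps. At a generic point of big quantum cohomology, the quantum connection of an orbifold $\cX$ splits formally into \emph{blocks}. Each block has a \emph{rank} $d$ and a \emph{height} $h$; the height is the largest order of pole at $z=0$ of an endomorphism that is horizontal in the $z$-direction. We call $(d,h)$ the \emph{type} of the block, and write $\bA(\cX)$ for the formal sum of the types of the blocks. Precise definitions are in \S\ref{blocks}. The first step is a blow-up formula.

\begin{theorem}[see Theorem~\ref{weights} for a more general result] \label{step one}
Let $\cX$ be a smooth proper Deligne--Mumford stack with projective coarse moduli space. Let $\widetilde{\cX}$ be either the blow-up of $\cX$ along a smooth substack $\cZ$ of codimension $r$, or the $r$th root stack of $\cX$ along a smooth divisor $\cZ$. Then
\[
\bA(\widetilde{\cX}) = \bA(\cX) + (r-1) \bA(\cZ).
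\]
\end{theorem}

\noindent Together with a similar formula for projective bundles, this shows that $\bA$ is an additive invariant on $\KVar/(\LL-1)$. It also allows us to compare the orbifold $[X^N/S_N]$ with varieties. We will see that $\bA([X^N/S_N])$ is the value of $\bA$ on an explicit polynomial in the classes $[\Sym^k X]$. The second step limits the types that a finitely generated subring can produce.

\begin{theorem}[see \S\ref{products}] \label{step two}
Let $Y_1, \ldots, Y_l$ be connected smooth projective varieties. There is a constant $C$ such that the type $(d,h)$ of every block of every finite product of copies of the $Y_i$ satisfies $h \leq C \log d$.
\end{theorem}

Under the hypothesis of Theorem~\ref{main}, the orbifold $[X^N/S_N]$ has a block of height at least $2N$. Its whole Chen--Ruan cohomology has dimension only $e^{O(\sqrt{N})}$. For large $N$ this violates the bound in Theorem~\ref{step two}, and Theorem~\ref{main} follows. This is the reason for working with orbifolds: we have no such bound on the Betti numbers of a resolution of $\Sym^N X$. A reader who is willing to accept the two steps can go from \S\ref{blocks} and Corollary~\ref{relations} directly to \S\ref{symmetric}.

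\subsection*{Connection to Earlier Work}
Before $\LL$ is inverted, Larsen and Lunts proved that a complex surface has rational zeta function exactly when its Kodaira dimension is negative~\cite{LL2004}. Shein proved irrationality in every dimension greater than one when $X$ has non-negative Kodaira dimension or carries a non-zero holomorphic form of positive even degree~\cite{Shein}; see also~\cite{Burke}. After $\LL$ is inverted, Larsen and Lunts found a K3 surface over $\QQ$ whose zeta function is irrational in the Grothendieck ring of $\QQ$-varieties~\cite{LL2020}. That result does not imply irrationality over $\CC$. Several of these papers also rule out weaker notions of rationality, described in~\cite{LL2004}. We do not treat those notions. Our conclusion is stronger in a different direction, since it rules out finite generation.

The idea of extracting additive invariants from the generic summands of the quantum connection is due to Katzarkov--Kontsevich--Pantev--Yu~\cite{KKPY}, who call these summands atoms. Our blocks are a variant of their atoms, and our height is a relative of the spectral dimension in~\cite{CKK}. For blow-ups of varieties, Theorem~\ref{step one} is a numerical shadow of Iritani's theorem~\cite{IritaniBlowups}; for projective bundles see~\cite{IritaniKoto}. The extension of Iritani's theorem to orbifolds is posed as a problem in~\cite{CKK}, and we prove only the numerical statement that we need. We take from~\cite{IritaniBlowups} the master space, the use of shift operators~\cite{Seidel,BMO,IritaniShift}, and their relation to the Quantum Riemann--Roch operator. In place of Iritani's Fourier transform we use the fact that a partial norm of the Seidel element is a unit.

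The proof of Theorem~\ref{step two} quantises a Hamiltonian flow on the spectral cover; that such flows preserve the spectral cover goes back to Hertling--Manin--Teleman~\cite{HMT}. Our formula for $\bA([X^N/S_N])$ is the analogue of a formula for derived categories proposed by Galkin--Shinder~\cite{GalkinShinder} and proved in~\cite{BGLL}, and the use of destackification follows~\cite{BGLL}. Lemma~\ref{gerbe} is an instance of gerbe duality~\cite{TangTseng}, proved by the method of~\cite{JarvisKimura}.

\section{The Quantum Connection and Its Blocks} \label{blocks}

\subsection{Notation}
An \emph{orbifold} will mean a smooth proper Deligne--Mumford stack over $\CC$ with projective coarse moduli space. It may be disconnected or have generic stabilisers. Such stacks are quotient stacks~\cite{Kresch}. We refer to~\cite{AGV,Tseng} for their Gromov--Witten theory.

Let $H = H(\cX)$ be the Chen--Ruan cohomology of an orbifold $\cX$, including the odd part. Parity refers to the unshifted cohomological degree, and $\deg$ denotes half of the age-shifted degree. Fix a homogeneous basis $\{\phi_a\}$, and let $\tau = \sum \tau^a \phi_a$ be a general \emph{even} class. Fix also an ample class $\omega$ that has integer degree on all twisted stable maps, and weight curves of class $\beta$ by $Q^{\omega \cdot \beta}$. The big quantum product $\star$ is then defined over $\CC\lb Q, \tau \rb$. The quantum connection consists of the commuting operators
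\begin{align*}
\nabla_a = \partial_a + z^{-1} \phi_a \star, && \nabla_Q = Q\partial_Q + z^{-1} \omega \star, && \nabla_z = z \partial_z + \mu - z^{-1} E \star,
\end{align*}
where $\mu(\phi_a) = (\deg \phi_a) \phi_a$ and $E = c_1(\cX) + \sum (1 - \deg \phi_a) \tau^a \phi_a$. The usual constant shift in $\mu$ will play no role. The fundamental solution $\sM = \sM_\cX(\tau)$, defined by
\[
(\sM \alpha, \alpha') = (\alpha, \alpha') + \sum_{n, \beta} \frac{Q^{\omega \cdot \beta}}{n!} \Big\langle \alpha, \tau, \ldots, \tau, \frac{\alpha'}{z - \psi} \Big\rangle_{0,n+2,\beta},
\]
satisfies
\begin{align} \label{fundamental}
\sM \circ \nabla_a = \partial_a \circ \sM, && \sM \circ \nabla_z = \big(z \partial_z + \mu - z^{-1} c_1(\cX)\big) \circ \sM.
\end{align}

\subsection{Blocks and their types}
We will use the following standard splitting lemma; cf.~\cite{HYZZ}.

\begin{lemma} \label{splitting}
Let $O$ be a field or a complete local ring, with a derivation $\partial$. Let $M$ be a finite free $O\lb z \rb$-module with a connection $\nabla = \partial + z^{-1} C(z)$, where $C(z)$ has no pole. Suppose that, over the residue field, $C(0)$ is a direct sum of operators with pairwise disjoint spectra. Then this decomposition lifts uniquely to a decomposition of $M$ that is stable under $z \nabla$. After inverting $z$, the summands are preserved by every connection that commutes with $\nabla$. They are also preserved by every operator that commutes with $\nabla$ and has the form $S(z) e^{-z \partial'}$, with $S(z)$ a matrix and $\partial'$ a derivation.
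\end{lemma}

\begin{proof}
Lift the decomposition to $M/zM$ by Hensel's lemma. The operator $\ad C(0)$ is invertible on off-diagonal blocks, so the off-diagonal part of $C(z)$ can be removed by a gauge transformation, order by order in $z$. Now consider an off-diagonal block of an operator that commutes with $\nabla$. Its leading coefficient in $z$ intertwines two operators with disjoint spectra, so it vanishes. The same argument gives uniqueness.
\end{proof}

Let $K$ be an algebraic closure of the fraction field of $\CC\lb Q, \tau \rb$. The algebra $(H^{\mathrm{even}} \otimes K, \star)$ has finitely many characters $\chi$, and a general constant direction separates them. Lemma~\ref{splitting} therefore gives a decomposition
\[
H \otimes K\lb z \rb = \bigoplus_\chi M_\chi
\]
compatible with the quantum connection, where $M_\chi / z M_\chi$ is the generalised eigenspace for $\chi$.

\begin{definition}
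The modules $M_\chi$ are the \emph{blocks} of $\cX$. The \emph{height} $h(M_\chi)$ is the least $h \geq 0$ such that $z^h \varphi$ preserves $M_\chi$ for every even $K\lp z \rp$-linear endomorphism $\varphi$ of $M_\chi[z^{-1}]$ that commutes with $\nabla_z$. The \emph{type} of $M_\chi$ is the pair $(\rk M_\chi, h(M_\chi))$, where the rank is the sum of the even and odd ranks. We set
\[
\bA(\cX) = \sum_\chi \big[\rk M_\chi, h(M_\chi)\big],
\]
an element of the free Abelian group on pairs of integers.
\end{definition}

The endomorphisms $\varphi$ here form a finite-dimensional $K$-vector space, so the height is finite. It depends only on the operator $\ad \nabla_z$ and the lattice $\End M_\chi$. It is unchanged by a field extension $K \subset K'$: applying a suitable $K$-linear map $K' \to K$ to the coefficients of a solution over $K'$ gives a solution over $K$ with the same order of pole. Clearly $\bA$ is additive on disjoint unions.

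\begin{lemma} \label{independence}
The invariant $\bA(\cX)$ is independent of $\omega$. It can also be computed over $\Bbbk\lb Q, \tau \rb$ after replacing $\tau$ by $\sigma^0 + \tau$. Here $\Bbbk$ is a field containing $\CC$, and $\sigma^0$ is an even untwisted class over $\Bbbk$ with no component in $H^0$. The factors $e^{\sigma^0 \cdot \beta}$ from the Divisor Equation are to be read as the values of a character with values in $\Bbbk^\times$.
\end{lemma}

\begin{proof}
Write $\tau = \tau_2 + \tau'$, where $\tau_2$ is the component in the untwisted $H^2$. By the Divisor Equation, the structure constants are obtained from series $\sum_\beta q^\beta f_\beta(\tau')$ by setting $q^\beta = Q^{\omega \cdot \beta} e^{\tau_2 \cdot \beta}$. By the dimension axiom, $f_\beta$ is a power series in the $\tau^a$ with $\deg \phi_a \leq 1$, whose coefficients are polynomials in the other $\tau^a$. Series of this form make up a domain. Each substitution in the statement is well-defined on this domain and commutes with the $\partial_a$. It is injective, because the functions $e^{\tau_2 \cdot \beta}$ are linearly independent. So all of these connections arise from a single one by field extension.
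\end{proof}

\section{Givental's Formalism and Torus Actions} \label{torus}

Let $T = \CC^\times$ act on an orbifold $\cW$. We assume that the action on each connected component $F$ of the fixed locus is trivial as an action on a stack. The normal bundle $N_F$ then has non-zero integer weights. Write $w_F$ for their sum.

\begin{theorem} \label{weights}
$\sum_F w_F \, \bA(F) = 0$.
\end{theorem}

\subsection{The equivariant quantum connection}
The equivariant Chen--Ruan cohomology $H_T$ of $\cW$ is free over $H^\bullet_T(\mathrm{pt}) = \CC[\lambda]$. Choose a homogeneous basis $\{\phi_a\}$, and lift $c_1(\cW)$ to a $\CC$-linear combination $c$ of the $\phi_a$. As before we obtain $\star$, $E$, $\mu$, $\nabla_a$ and $\sM_\cW$. The product is defined over
\[
R = \CC[\lambda]\lb Q, \tau \rb.
\]
Since $\lambda$ has degree one, the role of $\nabla_z$ is played by $\cG = z \partial_z + \lambda \partial_\lambda + \mu - z^{-1} E \star$. Homogeneity and the Divisor Equation give
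\begin{equation} \label{equivariant grading}
\sM_\cW \circ \cG = \big(z \partial_z + \lambda \partial_\lambda + \mu - z^{-1} c\big) \circ \sM_\cW.
\end{equation}
By virtual localisation~\cite{GraberPandharipande}, the coefficients of $\sM_\cW$ are rational functions of $\lambda$ and $z$. We always expand them at $z = 0$.

Let $\Bbbk$ be an algebraic closure of $\CC\lp \lambda^{-1} \rp(\log \lambda)$. On each component of the inertia stack of $F$, split $N_F$ formally into lines. Each line has a Chern root $\rho$, a weight $w$, and an age $f \in [0,1)$. Define the Stirling series $D(x)$ by
\[
\log D(x) = \frac{x \log x - x}{z} + \frac{\log x}{2} + \sum_{m \geq 1} \frac{B_{2m}}{2m(2m-1)} \Big(\frac{z}{x}\Big)^{2m-1}.
\]
It satisfies
\begin{align} \label{stirling}
D(x) = x \, D(x - z), && (x \partial_x + z \partial_z) \log D(x) = \frac{x}{z} + \frac{1}{2}.
\end{align}
Taking the product and the sum over the lines in $N_F$, set
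\begin{align*}
\Delta_F = e^{-g_F(\lambda)/z} \prod D(w \lambda + \rho - f z), && g_F(\lambda) = \sum \big(w \lambda \log (w \lambda) - w \lambda\big).
\end{align*}
We expand in powers of $\rho$ and $z$. Then $\Delta_F = e^{-\sigma^0_F/z} \Delta_F^+$, where $\Delta_F^+$ is an invertible power series in $z$ and $\sigma_F^0$ is an untwisted class as in Lemma~\ref{independence}.

Let $\cL_F$ be Givental's Lagrangian cone for $F$~\cite{Givental}, with the sign of $z$ chosen so that $z \sM_F(\sigma) 1 \in \cL_F$. Its tangent spaces are the spaces $\sM_F(\sigma) H(F)\lb z \rb$. The Quantum Riemann--Roch theorem of Coates--Givental and Tseng~\cite{CoatesGivental,Tseng} says that the cone for $F$ twisted by the inverse equivariant Euler class of $N_F$ is $\Delta_F \cL_F$.

\begin{proposition} \label{localisation}
There are even classes $\sigma_F \in H(F) \otimes \Bbbk\lb Q, \tau \rb$, and matrices $\sR_F \colon H_T \to H(F)$ with entries in $\Bbbk\lb Q, \tau, z \rb$, such that
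\begin{equation} \label{factorisation}
(\sM_\cW \alpha)\big|_F = \Delta_F \, \sM_F(\sigma_F) \, \sR_F \alpha \qquad \text{for all $\alpha \in H_T$.}
\end{equation}
The matrix $\sR = (\sR_F)_F$ is invertible. The components of the $\sigma_F - \sigma_F^0$, together with $Q$, form a system of formal coordinates on $\Bbbk\lb Q, \tau \rb$.
\end{proposition}

\begin{proof}
We argue as in~\cite{Brown,CCIT}. Apply virtual localisation to $(z \sM_\cW 1)|_F$. In a fixed stable map that contributes, the last marking lies either on a component that is not mapped into $F$, or on a maximal connected subcurve $C$ that is mapped into $F$. Let $\mathbf{t}(z)$ be $\tau|_F$ plus the total contribution from maps of the first kind. For these maps $\psi$ has non-zero weight, so $\mathbf{t}(z)$ is regular at $z=0$.

In a map of the second kind, each branch attached to $C$ is a fixed map of the first kind. Once we include the factor for smoothing the node, the branches and the other markings on $C$ together give insertions of $\mathbf{t}(-\psi)$. The remaining moving part is the inverse Euler class of $R\Gamma(C, N_F)$. Thus $(z \sM_\cW 1)|_F$ is the point on the twisted cone $\Delta_F \cL_F$ with input $\mathbf{t}$. The same calculation with one more insertion $\alpha$ shows that $(\sM_\cW \alpha)|_F$ lies in the tangent space at this point. This proves \eqref{factorisation}.

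At $Q = \tau = 0$ we have $\sM_\cW = 1$. So there $\sigma_F = \sigma_F^0$ and $\sR_F \alpha = (\Delta_F^+)^{-1} \alpha|_F$, and $\sR$ is invertible by the localisation theorem. By \eqref{fundamental}, $\sR$ takes $\nabla_a$ to $\partial_a + z^{-1} (\partial_a \sigma) \star$, where $\sigma = (\sigma_F)_F$. Applying this to the unit gives $\sR \phi_a = (\partial_a \sigma) \star \sR 1$ at $z=0$. Hence the Jacobian of $\sigma$ is invertible.
\end{proof}

\subsection{Shift operators}
Let $\mathcal{E} \to \PP^1$ be the bundle with fibre $\cW$ obtained by clutching with the $T$-action. Extend $\omega$ to $\mathcal{E}$, rescaling it if necessary so that degrees remain integers. Let $\nu_F$ be its degree on a constant section through $F$. Define $\cS$ to act on $H(F)$ by
\[
\cS_F = Q^{\nu_F} \prod \frac{\prod_{j \geq 0} \big(w \lambda + \rho - (f + j) z\big)}{\prod_{j \geq w} \big(w \lambda + \rho - (f+j) z\big)} \; e^{-z \partial_\lambda},
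\]
where the outer product runs over the lines in $N_F$. By \eqref{stirling},
\begin{align} \label{shift and delta}
\cS_F = Q^{\nu_F} c_F \, \Delta_F \, e^{-z \partial_\lambda} \Delta_F^{-1}, && c_F = \exp \frac{g_F(\lambda) - g_F(\lambda - z)}{z}.
\end{align}
Note that $c_F|_{z=0} = \prod (w \lambda)^w$ is a non-zero constant times $\lambda^{w_F}$.

\begin{proposition} \label{shift}
The operator $\bS = \sM_\cW^{-1} \cS \, \sM_\cW$ has the form $S(z) e^{-z \partial_\lambda}$ in the basis $\{\phi_a\}$, where $S(z)$ is an invertible matrix over $R[Q^{-1}]\lb z \rb$.
\end{proposition}

\begin{proof}
For varieties this is~\cite[Theorem~3.14]{IritaniShift}. We recall the argument in order to record the one change needed for orbifolds. The torus $T \times \CC^\times$ acts on $\mathcal{E}$, with the second factor rotating $\PP^1$ with weight $z$. It acts on the fibres over $0$ and $\infty$ through the characters $\lambda$ and $\lambda - z$. Consider the equivariant genus-zero invariants of $\mathcal{E}$ in section classes, with one marking over $0$, one marking over $\infty$, and any number of insertions of the class on the inertia stack of $\mathcal{E}$ induced by $\tau$. The moduli spaces are proper and the degrees are bounded below. So these invariants define a matrix $S(z)$ over $R[Q^{-1}]\lb z \rb$.

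A fixed stable map consists of a constant section through a point of some $F$, with trees attached over $0$ and $\infty$. The contributions of the trees sum to $\sM_\cW^{-1}$ and to $\sM_\cW|_{\lambda \mapsto \lambda - z}$. In the orbifold case the section has mutually inverse monodromies at $0$ and $\infty$, so sections are parametrised by the inertia stack of $F$. A line in $N_F$ gives a line bundle of degree $-w$ on the section. Its sections over $\CC^\times$ have weights $w \lambda + \rho + b z$ with $b \in -f + \ZZ$. Those with $0 \leq b \leq -w$ span $H^0$, and those with $-w < b < 0$ span $H^1$. Take the inverse Euler class of $H^0 - H^1$. When $f = 0$ there is a further factor $w\lambda + \rho$ from the localised Poincar\'e pairing. The result is the factor in $\cS_F$, and hence $S(z) e^{-z\partial_\lambda} = \bS$.

Clutching with the inverse action gives $\cS^{-1}$, up to a power of $Q$. So $\bS^{-1}$ also has entries in $R[Q^{-1}]\lb z \rb$.
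\end{proof}

\subsection{The proof of Theorem~\ref{weights}}
Let $K$ be an algebraic closure of the fraction field of $R$. Embed it in an algebraic closure $K'$ of the fraction field of $\Bbbk\lb Q, \tau \rb$. Lemma~\ref{splitting} decomposes $H_T \otimes K\lb z \rb$ into summands $M_\chi$, indexed by the characters of the even equivariant quantum cohomology. The operators $\cG$ and $\bS$ commute with the $\nabla_a$, so they preserve these summands. By Proposition~\ref{localisation} and Lemma~\ref{independence}, $\sR$ identifies the $M_\chi$, over $K'$, with the blocks of the fixed components. Thus each $\chi$ has a fixed component $F(\chi)$ and a type.

\medskip

\noindent \emph{The type of $\chi$ is Galois-invariant.} For the rank this is clear. For the height, we will reconstruct $\ad \nabla_z$ from $\cG$ and $\bS$. Let $\nabla_\lambda = \partial_\lambda + z^{-1} (\partial_\lambda \sigma_F) \star$ and $\nabla_z$ be the pullbacks along $\sigma_F$ of the quantum connection of $F$. By \eqref{stirling}, conjugating the operator on the right of \eqref{equivariant grading} by $\Delta_F$ adds $\sum (\rho/z - f)$ and a scalar. This cancels the contributions of $N_F$ to $c$ and to the age. So \eqref{fundamental}, \eqref{factorisation} and \eqref{shift and delta} give
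\begin{align} \label{in F gauge}
\sR_F \, \cG = (\nabla_z + \lambda \nabla_\lambda + \text{scalar}) \, \sR_F, && \sR_F \, \bS = Q^{\nu_F} c_F \, e^{-z \nabla_\lambda} \, \sR_F.
\end{align}
The exponential converges $(Q, \tau, z)$-adically, because $\partial_\lambda \sigma_F^0$ is nilpotent.

Modulo $z$, the second operator in \eqref{in F gauge} is quantum multiplication by an even element. Hence $S(0)$ has a single eigenvalue $s_\chi \in K$ on $M_\chi / z M_\chi$. The operator $\Ad \bS$ on $\End M_\chi$ is therefore unipotent modulo $z$, and its logarithm converges $z$-adically. We claim that, under $\sR$,
\[
\Ad \bS = \exp(-\ad (z \nabla_\lambda)) \qquad \text{on $\End M_\chi$.}
\]
Indeed, fix $\varphi \in \End M_\chi$ and work modulo a power of $z$. Then $(\ad (z\nabla_\lambda))^j \varphi = 0$ for large $j$, and only finitely many derivatives of the entries of $\varphi$ occur. Thus all terms in the formal identity
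\[
e^{-z \nabla_\lambda} \varphi = \big(e^{-\ad (z \nabla_\lambda)} \varphi\big) e^{-z \nabla_\lambda}
\]
have coefficients in one finitely generated $\Bbbk\lb Q, \tau \rb$-submodule of $K'$, and the sums converge there. This proves the claim. It follows that
\[
\ad \nabla_z = \ad \cG + \frac{\lambda}{z} \log \Ad \bS.
\]
The right-hand side is built canonically from operators defined over the fraction field of $R$. So Galois-conjugate characters have the same height.

\medskip

\noindent \emph{The norm of the Seidel element.} Fix a type $\theta$, and let $\mathsf{n}$ be the product of $s_\chi$ over all $\chi$ of type $\theta$. By Galois-invariance, $\mathsf{n}$ lies in the fraction field of $R$. By Proposition~\ref{shift}, both $\mathsf{n}$ and $\mathsf{n}^{-1}$ are integral over $R[Q^{-1}]$. The ring $R$ is regular, hence normal, and $Q$ is a prime element. So $\mathsf{n}$ is a power of $Q$ times a unit of $R$. The value of this unit at $Q = \tau = 0$ is a unit of $\CC[\lambda]$, that is, a constant.

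On the other hand, \eqref{in F gauge} shows that $s_\chi = Q^{\nu_F} c_F|_{z=0} \, u_\chi$, where $F = F(\chi)$. Here $u_\chi$ is an eigenvalue of a matrix over $\Bbbk\lb Q, \tau \rb$ that is unipotent modulo $(Q, \tau)$. The product of the $u_\chi$ lies in the fraction field of $\Bbbk\lb Q, \tau \rb$, so it lies in $1 + (Q, \tau)$. The constant above is therefore a non-zero multiple of $\prod_\chi \lambda^{w_{F(\chi)}}$. Thus $\sum_\chi w_{F(\chi)} = 0$, where the sum is over $\chi$ of type $\theta$. This is the coefficient of $\theta$ in Theorem~\ref{weights}. \qed

\subsection{Blow-ups and root constructions}
The following contains Theorem~\ref{step one}.

\begin{corollary} \label{relations}
Let $\cX$ and $\cZ$ be orbifolds.
\begin{enumerate}
\item If $V \to \cZ$ is a vector bundle of rank $r$, then $\bA(\PP(V)) = r \bA(\cZ)$.
\item If $\cZ \subset \cX$ has codimension $r$, then $\bA(\Bl_\cZ \cX) = \bA(\cX) + (r-1) \bA(\cZ)$.
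\item If $\cZ'$ is the gerbe of $r$th roots of a line bundle $L \to \cZ$, then $\bA(\cZ') = r \bA(\cZ)$.
\item If $\cX'$ is the $r$th root stack of $\cX$ along a divisor $\cZ$, then $\bA(\cX') = \bA(\cX) + (r-1) \bA(\cZ)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We apply Theorem~\ref{weights} four times.

For (1), take $\cW = \PP(V \oplus \cO)$. The fixed loci are $\PP(V)$ and $\cZ$, with $w_F = 1$ and $-r$.

For (2), take $\cW = \Bl_{\cZ \times \{0\}}(\cX \times \PP^1)$. The fixed loci are $\Bl_\cZ \cX$, $\cZ$ and $\cX$, with $w_F = 1$, $1-r$ and $-1$.

For (3), let $T$ act on $L$ with weight $r$, and let $\cW$ be the $r$th root stack of $\PP(L \oplus \cO)$ along the zero section of $L$. The fixed loci are $\cZ'$ and $\cZ$, with $w_F = 1$ and $-r$.

For (4), let $T$ act on $\PP^1$ with weight $r$ at $0$. Let $\cW$ be the $r$th root stack of $\Bl_{\cZ \times \{0\}}(\cX \times \PP^1)$ along the strict transform of $\cZ \times \PP^1$. The fixed loci are $\cX$, a gerbe of $r$th roots over $\cZ$, and $\cX'$, with $w_F = r$, $r-1$ and $-r$. Now use (3) and divide by $r$.

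In the last two cases the action on the fixed loci is trivial, because the weights of the line bundle whose root we take are divisible by $r$.
\end{proof}

\section{Blocks of Products} \label{products}

In this section we prove Theorem~\ref{step two}. The quantum connection of a product is a tensor product along the locus where $\tau$ is a sum of classes pulled back from the factors~\cite{Behrend}. We first bound heights on this locus, and then transport the bound to the generic point.

\subsection{Tensor products}

\begin{lemma} \label{tensor}
Each block $M$ of a smooth projective variety has a constant $c(M)$, equal to zero if $\rk M = 1$, with the following property. Let $M_1, \ldots, M_m$ be such blocks, and embed their fields of definition over $\CC$ in a common field. Then every $\nabla_z$-horizontal endomorphism of $(M_1 \otimes \cdots \otimes M_m)[z^{-1}]$ has a pole of order at most $\sum_j c(M_j)$.
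\end{lemma}

\begin{proof}
We use the Levelt--Turrittin theorem~\cite[Chapter~3]{vdPS}. For some $e$, the module $\End M \otimes K\lp z^{1/e} \rp$ has a basis in which
\[
\ad \nabla_z = z \partial_z + \Pi(z) + B.
\]
Here $\Pi$ is diagonal with entries in $z^{-1/e} K[z^{-1/e}]$, and $B$ is a matrix over $K$ that commutes with $\Pi$.

The eigenvalues of $B$ are complex numbers. To see this, group them by their classes in $K/\QQ$. There are no non-zero horizontal maps between the resulting summands, so each summand is stable under $\ad \nabla_a$ and $\ad \nabla_Q$. Flatness of its determinant shows that the trace of $B$ on it is killed by the $\partial_a$ and by $Q \partial_Q$. This trace therefore lies in $\CC$.

Let $c(M)$ be the largest absolute value of an eigenvalue of $B$, plus the largest order of pole of a basis element. If $\rk M = 1$ we use the identity as basis, so that $c(M) = 0$. Write a horizontal endomorphism in the tensor product of these bases. Its components vanish wherever the sum of the matrices $\Pi$ is non-zero. On the remaining components, the coefficient of $z^{-\nu}$ is either zero or an eigenvector, with eigenvalue $\nu$, of the sum of the matrices $B$. The bound follows.
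\end{proof}

\subsection{The proof of Theorem~\ref{step two}}
Let $Y = Y_{i_1} \times \cdots \times Y_{i_m}$. In this proof we also need the quantum connection in odd directions, so commutators are graded.

\medskip

\noindent \emph{Step 1: expansion about the product locus.} Let $s = (s^i)$ be coordinates, even and odd, on $\bigoplus_j H(Y_{i_j})$. Let $\iota$ be the sum of the pullbacks to $H(Y)$. Substitute
\[
\tau = \iota(s_0 + s) + t \, v,
\]
where $t$ is a single even variable, $s_0$ is a general even point, and $v$ is a general even class in a complement to the image of $\iota$. More precisely, the coordinates of $s_0$ and $v$ are new indeterminates, and we let $k$ be an algebraically closed field containing $\CC\lb Q, s_0 \rb[v]$. Set $O = k\lb s, t \rb$, and let $O_{\mathrm{red}}$ be its quotient by the odd variables. Taylor expansion gives an injection $\CC\lb Q, \tau \rb \to O_{\mathrm{red}}$. So we can compute the types of $Y$ over the algebraic closure of the fraction field of $O_{\mathrm{red}}$.

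Write $\nabla_i$, $\nabla_t$ and $\nabla_z$ for the pulled-back connection, and $C_i$ and $C_t$ for the reductions of $z \nabla_i$ and $z \nabla_t$ modulo $z$. At $t = 0$ the connection is the tensor product of those of the factors. In particular the $C_i$ generate the quantum cohomology at the closed point, and hence over $O$ by Nakayama's lemma. Use Lemma~\ref{splitting} to split the connection according to the characters at the closed point, and let $M$ be a summand. Then
\[
M_0 := M/tM = M_1 \otimes \cdots \otimes M_m,
\]
where $M_j$ is the Taylor expansion of a block of $Y_{i_j}$, extended in the odd directions. We will show that $M$ gives a single block of $Y$, and that
\begin{equation} \label{height bound}
h(M) \leq \sum_{j \colon \rk M_j \geq 2} \big(c(M_j) + \dim H^{\mathrm{odd}}(Y_{i_j})\big).
\end{equation}
There are at most $\log_2 \rk M$ terms in this sum, and they are bounded in terms of $Y_1, \ldots, Y_l$. So this will prove the theorem.

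\medskip

\noindent \emph{Step 2: a normal form.} We may subtract $d(u/z)$ from the connection, for any even $u \in O$. This affects neither the splitting nor the connection on $\End M$. Modulo $t$ and the odd variables, each $C_i$ has a single eigenvalue. These eigenvalues form a closed one-form, by flatness of the determinant. We may therefore assume that the $C_i$ are nilpotent on $M_0/zM_0$.

Since the $C_i$ generate, $C_t = P(s, t, C)$ for an even polynomial $P(s,t,p)$ in variables $p = (p_i)$ with coefficients in $O$. Twist again, by the formal solution of
\[
\partial_t u = P(s, t, \partial_s u), \qquad u|_{t=0} = 0.
\]
This removes the term of $P$ that is constant in $p$. The linear term is a $t$-dependent vector field in $s$, and we remove it by a change of coordinates that is the identity at $t=0$. We may thus assume that $P$ is at least quadratic in $p$.

\medskip

\noindent \emph{Step 3: the quantised flow.} Let $\cD$ be the algebra generated by $O$, $z$ and $p_i = z \partial/\partial s^i$, completed along the two-sided ideal $\fp = (z, p)$. It acts on $M$, with $p_i$ acting as $z \nabla_i$. This is well-defined because a power of $\fp$ maps $M$ into $(z,t) M$. Lift $P$ to an element $\hat{P} \in \fp^2$. The operator $z \nabla_t - \hat{P}$ vanishes on $M/zM$, so
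\[
\xi = \nabla_t - z^{-1} \hat{P}
\]
preserves $M$. For $a \in \cD$ we have $[\xi, a] = \partial_t a - \Lambda(a)$, where $\Lambda = z^{-1} \ad \hat{P}$. The derivation $\Lambda$ maps $\fp^n$ into $\fp^{n+1}$ for all $n \geq 0$.

For $a \in \cD$ independent of $t$, let $\Theta(a)$ be the solution of $\partial_t \Theta(a) = \Lambda \Theta(a)$ that equals $a$ at $t=0$. For $x \in M_0$, let $U(x) \in M$ be the solution of $\xi U(x) = 0$ that equals $x$ at $t=0$. Extend both maps linearly over $k\lb t \rb$. Then $\Theta$ is an automorphism of $\cD$ that acts trivially on each $\fp^n/\fp^{n+1}$, and $U \colon M_0\lb t \rb \to M$ is a $k\lb t, z \rb$-linear bijection.

The commutator $[\xi, z \nabla_z] = [z \nabla_z, z^{-1} \hat{P}]$ is given by an element of $\cD$. So we can solve $[\xi, z \nabla_z + b] = 0$ for an element $b \in \cD$ that vanishes at $t=0$. Uniqueness of solutions gives
\begin{align} \label{intertwine}
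U \circ a = \Theta(a) \circ U \quad \text{for $a \in \cD$}, && U \circ z \nabla_z = (z \nabla_z + b) \circ U.
\end{align}
For some $n$ we have $\fp^n M_0 \subset z M_0$. Since $\Theta(\fp^n) = \fp^n$, it follows that
\begin{equation} \label{nilpotent}
\fp^n M \subset z M.
\end{equation}
So the $C_i$ are nilpotent over all of $O$. As they generate the quantum cohomology, $M$ gives a single block of $Y$.

\medskip

\noindent \emph{Step 4: the height.} Let $K'$ be a field containing $O_{\mathrm{red}}$, with commuting extensions of the even derivations $\partial / \partial s^i$. Let $O'$ be obtained from $K'$ by adjoining the odd variables, and define $\cD'$ using $O'$ in place of $O$. Modulo any power of $\fp$, the maps $\Theta^{\pm 1}$ are differential operators in $s$ of finite order, with coefficients in $O$. By \eqref{intertwine} and \eqref{nilpotent}, the same holds for $U^{\pm 1}$ modulo any power of $z$. So $\Theta$ and $U$ extend to bijections over $O'$, and \eqref{intertwine} continues to hold.

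The even $\nabla_z$-horizontal endomorphisms of our block form a finite-dimensional vector space, with a flat connection in the even $s$-directions. Choose $K'$ so that this connection has a basis of flat sections. One of them, $\varphi$ say, has a pole of order $h(M)$. Extend $\varphi$ by parallel transport in the odd directions. It then commutes with $\cD'$ and with $\nabla_z$, and it has a pole of order at least $h(M)$.

By \eqref{intertwine}, $\varphi_0 = U^{-1} \varphi U$ also commutes with $\cD'$ and with $\nabla_z$. In particular it is an $O'\lp z \rp$-linear endomorphism of $M_0 \otimes O'\lp z \rp$. It has the same order of pole as $\varphi$. Lemma~\ref{tensor} bounds the pole of $\varphi_0$ modulo the odd variables, and we recover $\varphi_0$ from this reduction by parallel transport in the odd directions. This transport is a tensor product. The factor acting on $\End M_j$ has a pole of order at most $\dim H^{\mathrm{odd}}(Y_{i_j})$, and is trivial if $\rk M_j = 1$. This proves \eqref{height bound}. \qed

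\section{Symmetric Powers} \label{symmetric}

\subsection{Additive invariants}
Let $G$ be a finite group. By Bittner's theorem~\cite[Theorem~3.1 and \S7]{Bittner}, the Grothendieck group of quasiprojective $G$-varieties is generated by smooth projective $G$-varieties. The relations are $[\varnothing] = 0$ and $[\Bl_Z V] - [\PP(N_{Z/V})] = [V] - [Z]$, for $Z \subset V$ smooth, closed and invariant. By Corollary~\ref{relations}, the assignment $V \mapsto \bA([V/G])$ therefore extends to an additive invariant $\bA_G$ of quasiprojective $G$-varieties. It is compatible with induction from subgroups, since this is so on generators.

When $G$ is trivial we write $\bA$ for $\bA_G$. As $\bA(V \times \PP^1) = 2 \bA(V)$, the map $\bA$ vanishes on the ideal $(\LL - 1) \subset \KVar$.

\begin{lemma} \label{free}
If $G$ acts freely on a smooth quasiprojective variety $V$, then $\bA_G(V) = \bA(V/G)$.
\end{lemma}

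\begin{proof}
For an orbifold $\cX$ with a simple normal crossing divisor $D = \bigcup D_i$, set
\[
\bA(\cX, D) = \sum_J (-1)^{|J|} \bA(D_J), \qquad \text{where $D_J = \bigcap_{i \in J} D_i$.}
\]
We claim that this is unchanged by two operations, if we replace $D$ by its reduced preimage.

The first is the blow-up along a smooth connected $\cZ \subset D_i$ that has normal crossings with $D$. The stratum $D_J$ is replaced by its blow-up along $\cZ \cap D_J$, and the exceptional divisor of this blow-up appears with the opposite sign. By Corollary~\ref{relations}(1) and (2), the total change is $-\sum_J (-1)^{|J|} \bA(\cZ \cap D_J)$. This vanishes, as the terms for $J$ and $J \cup \{i\}$ cancel.

The second is the root construction along some $D_i$. By Corollary~\ref{relations}(3) and (4), this preserves $\bA(D_J) - \bA(D_{J \cup \{i\}})$ for each $J$ not containing $i$.

Now choose an equivariant smooth projective compactification $\overline{V}$ whose boundary consists of smooth invariant divisors with normal crossings. Let $\cX = [\overline{V}/G]$, with boundary $D$, so that $\bA_G(V) = \bA(\cX, D)$. The destackification theorem of Bergh--Rydh~\cite{BerghRydh} gives a sequence of blow-ups along smooth centres that have normal crossings with the boundary, and of root constructions along boundary components, with the following property. The resulting stack has a smooth coarse space $Y$, the image $D_Y$ of the boundary has simple normal crossings, and the stack is an iterated root stack of $Y$ along components of $D_Y$. The construction is functorial, so it does nothing over the variety $V/G = \cX \setminus D$. Hence $\bA(\cX, D) = \bA(Y, D_Y) = \bA(V/G)$.
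\end{proof}

\subsection{Gerbes}
Let $\eta = (\eta_1, \ldots, \eta_\ell)$ be a partition. Set $G_0 = \prod_i S_{\eta_i}$. Let $\Gamma \subset S_\ell$ be the group that permutes equal parts, and let $G = G_0 \rtimes \Gamma$.

\begin{lemma} \label{gerbe}
Let $V$ be a quasiprojective $\Gamma$-variety, on which $G_0$ acts trivially. Then
\[
\bA_G(V) = \bA_\Gamma(V \times \Irr G_0).
\]
\end{lemma}

\begin{proof}
We may assume that $V$ is smooth and projective. The direct sum of the irreducible representations $\pi$ of $G_0$ is a representation of $G$, with $\Gamma$ permuting tensor factors. For $\gamma \in \Gamma$ fixing $\pi$, and $g \in G_0 \gamma$, set
\[
e_\pi(g) = \frac{\dim \pi}{|G_0|} \tr(g \mid \pi).
\]
These functions form a basis for the $G_0$-conjugation-invariant functions on $G_0 \gamma$. They therefore give a graded isomorphism between the Chen--Ruan cohomology groups
\[
\Big(\bigoplus_{\gamma \in \Gamma} H^\bullet\big(V^\gamma \times (\Irr G_0)^\gamma\big)\Big)^\Gamma \cong \Big(\bigoplus_{g \in G} H^\bullet(V^g)\Big)^G,
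\]
and this matches the first Chern classes. By Schur's lemma and orthogonality, $\sum_{g \in G_0 \gamma} e_\pi(g) g^{-1}$ acts on the sum of the irreducible representations as the projection to $\pi$. So, if $\gamma_1 \cdots \gamma_n = 1$,
\begin{equation} \label{frobenius}
\frac{1}{|G_0|} \sum_{\substack{g_i \in G_0 \gamma_i \\ g_1 \cdots g_n = 1}} \prod_{i=1}^n e_{\pi_i}(g_i) =
\begin{cases}
(\dim \pi / |G_0|)^2 & \text{if $\pi_1 = \cdots = \pi_n = \pi$,} \\
0 & \text{otherwise.}
\end{cases}
\end{equation}

Let $\cK_G \to \cK_\Gamma$ be the map between the spaces of genus-zero twisted stable maps to $[V/G]$ and to $[V/\Gamma]$. It is a base change of the map between the smooth stacks of admissible $G$-covers and $\Gamma$-covers of prestable curves, and the relative obstruction theories agree. The latter map is proper and quasi-finite. So virtual classes push forward according to its degree over smooth curves~\cite{Costello,HerrWise}.

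Pass to the finite \'etale cover of $\cK_\Gamma$ on which a point of the $\Gamma$-cover is chosen over each marking. An insertion is then a sum of classes pulled back from $V^{\gamma_i}$, each multiplied by a locally constant function $e_{\pi_i}(g_i)$ of the monodromy. Transport the $\gamma_i$ and $\pi_i$ to a common base point. The degree of $\cK_G \to \cK_\Gamma$, weighted by these functions, is then the left-hand side of \eqref{frobenius}. The transported $\pi_i$ agree exactly when they extend to a locally constant equivariant map from the $\Gamma$-cover to $\Irr G_0$. This is the same as a lift of the stable map to $[(V \times \Irr G_0)/\Gamma]$.

Thus the genus-zero invariants of $[V/G]$ and $[(V \times \Irr G_0)/\Gamma]$ agree, up to the constant factor $(\dim \pi/|G_0|)^2$ on each connected component of the latter. The Poincar\'e pairings differ by the same factor, so the quantum connections coincide.
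\end{proof}

\begin{proposition} \label{mckay}
Let $X$ be a smooth projective variety, and let $c_N \in \KVar$ be the coefficient of $t^N$ in $\prod_{k \geq 1} Z_X(t^k)$. Then $\bA([X^N/S_N]) = \bA(c_N)$.
\end{proposition}

\begin{proof}
Stratify $X^N$ by the partition $\eta$ of $N$ that records which points coincide. The stratum for $\eta$ is induced from the $G$-variety $V_\eta$ of $\ell$ distinct ordered points, and $\Gamma$ acts freely on $V_\eta$. Lemmas~\ref{gerbe} and~\ref{free} give
\[
\bA([X^N/S_N]) = \sum_\eta \bA\big((V_\eta \times \Irr G_0)/\Gamma\big).
\]
Irreducible representations of symmetric groups are indexed by partitions. So the varieties on the right together parametrise finite subsets of $X$ in which each point is labelled by a non-empty partition, with total size $N$. Record at each point the number of parts equal to $k$. This gives a sequence of effective zero-cycles, of degrees $d_k$ with $\sum k d_k = N$. The result is a bijective morphism to $\coprod \prod_k \Sym^{d_k} X$, and so the two sides have the same class in $\KVar$.
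\end{proof}

\subsection{A block of large height}

\begin{proposition} \label{large height}
Let $X$ be a connected smooth projective variety whose MRC quotient has dimension $b \geq 2$. Then $\cX = [X^N/S_N]$ has a block of height at least $bN$.
\end{proposition}

\begin{proof}
Let $X \dashrightarrow B$ be the MRC fibration, with $B$ smooth and projective. It restricts to a smooth proper morphism $X^\circ \to B^\circ$ between dense open sets~\cite[IV.5]{Kollar}. The variety $B$ is not uniruled~\cite{GHS}, so $K_B$ is pseudo-effective~\cite{BDPP}. Since $b \geq 2$, the group $S_N$ acts on $B^N$ without reflections, and every non-trivial element has age at least one. By the Reid--Tai criterion, $\Sym^N B$ has canonical singularities; cf.~\cite{ArapuraArchava}. So a resolution of $\Sym^N B$ has pseudo-effective canonical class, and $\Sym^N B$ is not uniruled.

Let $\Omega \subset \Sym^N B$ parametrise distinct points of $B^\circ$. An open subscheme $\cX^\circ \subset \cX$ is smooth and proper over $\Omega$. Let $\Phi \subset \cX$ be the fibre over a very general point $y \in \Omega$. It has codimension $bN$.

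Fix a moduli space $\cK$ of genus-zero twisted stable maps to $\cX$. Suppose that the image of such a map meets a fibre of $\cX^\circ \to \Omega$ without being contained in it. Then there is a rational curve in $\Sym^N B$ through the corresponding point. The points of $\Omega$ for which this happens in $\cK$ form a constructible set that is not dense. So $y$ has an open neighbourhood $\Omega'$ such that every map in $\cK$ that meets a fibre over $\Omega'$ lies in that fibre. The preimage of $\Omega'$ under $\ev_i$, and its map to $\Omega'$, are then independent of the marking $i$. Pulling back the class of $y$ in cohomology with supports, we see that $\ev_i^*[\Phi] \in H^\bullet(\cK)$ is independent of $i$.

It follows that the operator $\varphi = [\Phi] \cup$ commutes with every quantum multiplication. It therefore commutes with the $\nabla_a$, and preserves the blocks. Since $[\mu, \varphi] = bN \varphi$, the operator $z^{-bN} \varphi$ commutes with $\nabla_z$. Finally $[\Phi] \neq 0$, so $\varphi$ is non-zero modulo $z$ on some block. That block has height at least $bN$.
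\end{proof}

\subsection{The proof of Theorem~\ref{main}} \label{proof of main}
Suppose that the classes $[\Sym^N X]$ lie in a finitely generated $\QQ$-subalgebra. After enlarging it, we may assume that it is generated by connected smooth projective varieties $Y_1, \ldots, Y_l$. It contains every $c_N$. By Proposition~\ref{mckay}, $\bA([X^N/S_N])$ is then a $\QQ$-linear combination of elements $\bA(Y)$, where each $Y$ is a product of copies of the $Y_i$. So every type that occurs in $[X^N/S_N]$ occurs in such a product. By Theorem~\ref{step two} it satisfies $h \leq C \log d$, with $C$ independent of $N$.

Let $n = \dim H^\bullet(X)$. The Chen--Ruan cohomology of $[X^N/S_N]$ is $\bigoplus_\eta H^\bullet(X^\ell)^\Gamma$. Its dimension is at most the coefficient of $t^N$ in $\prod_k (1 - t^k)^{-n}$, which is at most $\exp\big(\pi \sqrt{2nN/3}\big)$. Proposition~\ref{large height} now gives
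\[
2N \leq C \pi \sqrt{2nN/3} \qquad \text{for all $N$,}
\]
which is false. \qed

\section{Examples}

We end by showing what Theorem~\ref{main} says in some familiar cases, and where it stops. We will use the identity $Z_{V \times \mathbb{A}^1}(t) = Z_V(\LL t)$~\cite[Lemma~4.4]{Gottsche}, and the fact that $Z_V$ is multiplicative for decompositions of $V$ into locally closed pieces.

\begin{example}
Let $X \subset \PP^4$ be a smooth quintic threefold. All of its even cohomology is algebraic, and the Hodge--Deligne realisation of $Z_X$ is a rational function. But $X$ is not uniruled, so $Z_X$ is irrational over $\KVar[\LL^{-1}]$. The same holds for every smooth projective variety that dominates $X$. It holds in particular for rationally connected fibrations over $X$ with fibres of positive dimension. These have negative Kodaira dimension and no holomorphic forms of positive even degree, so they satisfy neither hypothesis in~\cite{Shein}.
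\end{example}

\begin{example}
A smooth projective surface $S$ of negative Kodaira dimension has class $[C](1 + \LL) + k \LL$, for some curve $C$ and integer $k$. So $Z_S$ is rational. Every other smooth projective surface is non-uniruled. Thus the criterion of Larsen--Lunts for surfaces remains true after $\LL$ is inverted.
\end{example}

\begin{example}
Let $S \subset \PP^4$ be a smooth complete intersection of a quadric and a cubic, and let $X = \Bl_S \PP^4$. This is a blow-up of the kind considered in~\cite{CLS}. We have $Z_X(t) = Z_{\PP^4}(t) \, Z_S(\LL t)$, and $S$ is a K3 surface. Hence the rational fourfold $X$ has an irrational zeta function, both before and after $\LL$ is inverted. So the converse of Corollary~\ref{main corollary} is false, and rationality of $Z_X$ is not a birational invariant.
\end{example}

\begin{remark}
When $X$ is a curve, $\Sym^N X$ is a projective bundle over the Jacobian for large $N$, and the proof of Proposition~\ref{large height} breaks down, as it must. The rest of the argument applies to any smooth projective $X$. It shows that if $Z_X$ is rational over $\KVar[\LL^{-1}]$, then the blocks of $[X^N/S_N]$ have height $O(\sqrt{N})$. It would be interesting to compute these heights for Fano manifolds, beginning with cubic and quartic threefolds.
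\end{remark}

\end{document}
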